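# Learning Ricci curvature without losing two derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ache and Warren proved that the Ricci curvature of a smooth closed $d$-dimensional submanifold can be estimated consistently from $n$ uniform samples. For $C^k$ submanifolds, the best known rate is $n^{-(k-2)/d}$, up to logarithms. It comes from the optimal estimator of the second fundamental form due to Aamari and Levrard. We show that Ricci curvature can be estimated polynomially faster whenever the metric has any intrinsic smoothness beyond what the embedding guarantees. For $k>2$ and a sufficiently smooth metric, the rate becomes $n^{-k/d+o(1)}$, the rate for estimating the submanifold itself. In high codimension we determine the minimax exponent for all $d\ge3$, all $k\ge4$ and every intrinsic smoothness. We also obtain polynomial rates for $C^{1,\gamma}$ embeddings, which need not have a second fundamental form. One estimator without tuning parameters attains these rates almost surely.

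## 1. Introduction

### 1.1 The problem and previous results

Let $\Sigma\subset\mathbb R^D$ be a closed submanifold of dimension $d\ge2$, and let $X_1,\dots,X_n$ be independent uniform points on it. Write $\Pi_x$ for the orthogonal projection onto $T_x\Sigma$.

An *estimator* assigns to each $x\in\mathbb R^D$, as a function of the data, an orthogonal projection $\hat\Pi(x)$ and a symmetric form $\hat R(x)=\hat\Pi(x)\hat R(x)\hat\Pi(x)$. These are an approximate tangent plane and a Ricci matrix on that plane. As in [3], we test the estimator on true tangent vectors:
$$
\ell(\hat R,\Sigma)=\sup_{x\in\Sigma}\ \sup_{\tau\in T_x\Sigma,\ |\tau|=1}\big|\hat R(x)(\tau,\tau)-\mathrm{Ric}_x(\tau,\tau)\big|.
$$

The main theorem of Ache and Warren [3] gives, for smooth $\Sigma$, an estimator whose error at a fixed $x$ tends to zero almost surely. It gives no rate.

The best previous rate that I know of is due to Aamari and Levrard [2, Theorems 4 and 5]. They consider $C^k$ submanifolds, with $k\ge3$ a known integer, and densities bounded above and below. They estimate the second fundamental form $\mathrm{II}$ at the sample points with error
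$$
(\log n/n)^{(k-2)/d},\tag{1}
$$
and prove that this exponent is optimal for $\mathrm{II}$. The Gauss equation transfers the upper bound to Ricci curvature.

The recent curvature estimators of Lê [13] and, under Gaussian noise, of Chen, Li and Yao [6] also go through $\mathrm{II}$. García Trillos and Weber [9] prove error bounds for Ollivier's curvature given accurate geodesic distances, which they propose to obtain from an estimate of $\mathrm{II}$. Hickok and Blumberg [11] prove consistency of an intrinsic estimator of scalar curvature. None of these improves on (1). Geodesic distances, by contrast, can be estimated at rate $(\log n/n)^{k/d}$ [1, 4].

### 1.2 Results

We measure the smoothness of the embedding and of the metric separately. For real $t>0$, $C^t$ means $C^{j,t-j}$ with $j=\lceil t\rceil-1$. We write $B_r$ for the ball of radius $r$ about $0\in\mathbb R^d$.

**Definition.** Let $k>1$, $s>2$, $s\ge k$ and $L\ge1$. The class $\mathcal M=\mathcal M(k,s,L)$ consists of the nonempty compact sets $\Sigma\subset\bar B(0,L)\subset\mathbb R^D$ with the following property. Every $x\in\Sigma$ has a *chart* $\psi:\bar B_{1/L}\to\Sigma$ whose image contains $\Sigma\cap B(x,L^{-2})$ and which satisfies
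$$
\psi(0)=x,\qquad |\psi(z)-\psi(z')|\ge|z-z'|/L,\qquad \|\psi\|_{C^k}\le L,\qquad \|d\psi^Td\psi\|_{C^s}\le L .
$$

Transition maps are isometries between $C^s$ metrics, hence are $C^3$ [15]. So $\mathrm{Ric}_x$ is a well-defined form on $T_x\Sigma$, even when $k<2$.

The case $s=k$ is the classical one. For noninteger $k>2$, every closed $C^k$ submanifold lies in some $\mathcal M(k,k,L)$. Indeed, its Ricci tensor is $C^{k-2}$ by the Gauss equation, so its metric is $C^k$ in harmonic coordinates [8]. At the other extreme, a $C^k$ isometric embedding of a smooth Riemannian manifold has every $s$. This includes the $C^{1,\gamma}$ Nash–Kuiper embeddings [7].

Put $\kappa=\min\{k,2k-2\}$ and $\alpha=\min\{\alpha_1,\alpha_2,\alpha_3\}$, where
$$
\alpha_1=k,\qquad \alpha_2=(s-2)\,\frac{2k+d}{2s+d},\qquad \alpha_3=(s-2)\,\frac{2k-2}{s}.
$$

**Theorem 1 (upper bounds).** Fix $\mathcal M$ and $\varepsilon>0$. There are estimators with the following properties, uniformly over $\Sigma\in\mathcal M$.

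(a) Let $h>0$ be small and given. Suppose the data form a finite set $\mathbb X$ with
$$
\sup_{x\in\Sigma}\operatorname{dist}(x,\mathbb X)\le h,\qquad \max_{p\in\mathbb X}\operatorname{dist}(p,\Sigma)\le h^k .
$$
Then $\ell(\hat R,\Sigma)\le Ch^{\kappa(s-2)/s-\varepsilon}$. If neither $k$ nor $s$ is an integer, one can take $\varepsilon=0$.

(b) For a uniform sample of sufficiently large size $n$, with probability at least $1-n^{-2}$,
$$
\ell(\hat R,\Sigma)\le n^{-\alpha/d+\varepsilon}.
$$

In both cases $\sup_{x\in\Sigma}\|\hat\Pi(x)-\Pi_x\|^2$ obeys the same bound.

Part (a) applies to samples from any density bounded below, with $h\asymp(\log n/n)^{1/d}$. For $k\ge2$ we have $\alpha\ge k(s-2)/s$. The latter equals $k-2$ when $s=k$ and **is strictly larger for every $s>k$**. Moreover,
$$
\alpha=k\quad\text{if}\quad k>2\ \text{ and }\ s\ge\max\Big\{k+2+\frac{4k}d,\ \frac{4(k-1)}{k-2}\Big\}.
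$$

**Theorem 2 (no tuning).** There is one sequence of estimators, depending only on $D$, with the following property. For all $d,k,s,L$ and every $\Sigma\in\mathcal M(k,s,L)$, under uniform sampling,
$$
\ell(\hat R_n,\Sigma)\le n^{-\alpha/d+o(1)}\quad\text{almost surely}.
$$
In particular, if $\Sigma$ is smooth, then almost surely $n^a\,\ell(\hat R_n,\Sigma)\to0$ for every $a$.

The last statement has the hypotheses of the Ache–Warren theorem. It strengthens their pointwise consistency to uniform convergence faster than every power of $n$.

**Theorem 3 (lower bounds).** Let $k>2$, $D>d(d+1)$ and $L\ge L_0(d,D,k,s)$.

(a) Suppose that $\alpha=\alpha_2$, or that $\alpha=\alpha_1$ and $d\ge3$. Then, under uniform sampling, for every $\varepsilon>0$,
$$
\liminf_{n\to\infty}\ \inf_{\hat R}\ \sup_{\Sigma\in\mathcal M}\ \mathbb P\big(\ell(\hat R,\Sigma)>n^{-\alpha/d-\varepsilon}\big)\ge\tfrac12 .
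$$

(b) For every $d\ge2$ and $s\ge k$, the same bound holds for estimating $\mathrm{II}_x(\tau,\tau)$, with $k-2$ in place of $\alpha$.

(c) In the setting of Theorem 1(a), every estimator has worst-case error at least $ch^{k(s-2)/s}$.

We have $\alpha_3<\alpha_1$ exactly when $s(k-2)<4(k-1)$. We have $\alpha_3<\alpha_2$ exactly when $2d(k-1)<s(d+4-2k)$. Together these force $k<4-8/(d+4)$.

Hence, under the assumptions of Theorem 3, **$\alpha/d$ is the minimax exponent for every $s\ge k$ whenever $d\ge3$ and $k\ge4-8/(d+4)$**. By part (b), intrinsic smoothness does not help to estimate $\mathrm{II}$. For $s>k$, Ricci curvature is therefore strictly easier to estimate than $\mathrm{II}$ on the same class.

The table gives examples for $d=3$, ignoring factors $n^{o(1)}$.

| Embedding | Metric | Rate (1) | This paper |
|---|---|---|---|
| $C^{1,1/2}$ | smooth | does not apply | $n^{-1/3}$ |
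| $C^{1,1}$ | smooth | does not apply | $n^{-2/3}$ |
| $C^3$ | $s\ge9$ | $n^{-1/3}$ | $n^{-1}$, optimal |
| $C^4$ | $s=6$ | $n^{-2/3}$ | $n^{-44/45}$, optimal |
| $C^4$ | $s\ge12$ | $n^{-2/3}$ | $n^{-4/3}$, optimal |

I do not claim optimality outside the range of Theorem 3. The estimators involve a search over candidate manifolds, and I make no claim of computational efficiency.

### 1.3 Method

Suppose two $C^k$ manifolds, $k>2$, pass through the same $h$-dense set. Their second fundamental forms can differ by $h^{k-2}$, but their metrics differ only by $h^k$. This fact also underlies [1, 4].

We prove an expansion of Ricci curvature that is linear in the difference of the metrics and involves none of its derivatives. It holds even though the correspondence between the manifolds is rough. The linear term is an integral over a ball of radius $r\ge h$, and we estimate it with fresh samples. This last step is the variance-reduction idea of Bakhvalov [5].

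In Sections 2–4 we assume that neither $k$ nor $s$ is an integer. The general case follows by decreasing them slightly and increasing $L$. Constants in these sections depend only on $d,D,k,s,L,\varepsilon$. We work on balls of fixed small radius, which we shrink finitely many times.

## 2. Two manifolds through the same points

Let $\Sigma_0\in\mathcal M$, and let $\psi_0$ be a chart at $y\in\Sigma_0$. Put
$$
g_0=d\psi_0^Td\psi_0,\qquad P=g_0^{-1}d\psi_0^T .
$$
Then $P\,d\psi_0=I$, and $d\psi_0P$ is the orthogonal projection onto the tangent plane.

For $x$ in a fixed ball about $y$ in $\mathbb R^D$, the inverse function theorem defines $Z_0(x)\in\mathbb R^d$ by $P(0)\big(x-\psi_0(Z_0(x))\big)=0$. Set
$$
N(x)=x-\psi_0(Z_0(x)).
$$
The maps $Z_0$ and $N$ are bounded in $C^k$, and $N$ vanishes on $\Sigma_0$ near $y$.

Let $\tilde P=P$ if $k>2$. If $k<2$, let $\tilde P$ be a mollification of $P$ at scale $h$, so that
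$$
|\tilde P-P|\lesssim h^{k-1},\qquad |d\tilde P|\lesssim h^{k-2},\qquad |d^2\tilde P|\lesssim h^{k-3}.\tag{2}
$$
Define an approximate normal projection by
$$
Z(x)=Z_0(x)+\tilde P(Z_0(x))\,N(x).
$$
For $k>2$, let $\mathrm{II}_0$ be the second fundamental form in the chart $\psi_0$, and define the symmetric matrix
$$
b(x)=-2\big\langle \mathrm{II}_0(Z_0(x)),N(x)\big\rangle .
$$
All these objects depend only on $\psi_0$ and $h$.

**Lemma 4.** Let $h$ be small. Suppose that $\Sigma\in\mathcal M$ has a $2h$-dense subset lying within $3h^k$ of $\Sigma_0$, and that $\operatorname{dist}(y,\Sigma)\le4h$. There are constants $c_1,c_2,\gamma_0>0$ such that $Z$ maps
$$
U=\{x\in\Sigma:\ |x-y|<c_1,\ |Z(x)|<c_2\}
$$
bijectively onto $B_{c_2}$. The inverse is $\psi_1\circ\Phi$, where $\psi_1$ is a chart of $\Sigma$. The map $\Phi$ is uniformly bi-Lipschitz, bounded in $C^{1+\gamma_0}$, and satisfies $\Phi(0)=O(h)$.

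Write the metric of $\Sigma$ in the coordinates $Z$ as $g_0+\eta$. For $x\in U$ and unit $\tau\in T_x\Sigma$,
$$
|N(x)|\lesssim h^k,\qquad |dN\,\tau|\lesssim h^{k-1},\tag{3}
$$
$$
dZ\,\tau=P(Z_0(x))\tau+O(h^\kappa),\qquad \|\eta\|_\infty\lesssim h^\kappa,\tag{4}
$$
$$
\eta(Z(x))=b(x)+O(h^{2k-2})\qquad\text{if }k>2.\tag{5}
$$

*Proof.* Let $\psi_1$ be a chart at a point of $\Sigma$ within $4h$ of $y$.

*Step 1: proof of (3).* The function $f=N\circ\psi_1$ is bounded in $C^k$ and is $O(h^k)$ on a $2Lh$-dense set. Let $T$ be its Taylor polynomial of degree $\lfloor k\rfloor$ at a point $z$.

Take $C_1\ge2L$. On $B(z,C_1h)$, equivalence of norms on polynomials gives $\sup|\nabla T|\le C(C_1h)^{-1}\sup|T|$. Every point of this ball is within $4Lh$ of a point of the dense set inside the ball. Hence
$$
\sup|T|\le C'(C_1)\,h^k+\frac{4LC}{C_1}\sup|T| .
$$
For a large fixed $C_1$, this gives $|T(z)|\lesssim h^k$ and $|\nabla T(z)|\lesssim h^{k-1}$, which is (3).

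*Step 2: the metric.* Evaluate $P$, $\psi_0$ and $g_0$ at $Z_0(x)$ unless indicated otherwise. Put $\zeta=dZ_0\,\tau$ and $v=P\tau$. Differentiating $x=\psi_0(Z_0)+N$ gives $\tau=d\psi_0\,\zeta+dN\,\tau$. So $\tau$ is within $O(h^{k-1})$ of the image of $d\psi_0$. Applying $P$, and then Pythagoras' theorem, gives
$$
v=\zeta+P\,dN\,\tau,\qquad g_0(v,v)=1+O(h^{2k-2}).\tag{6}
$$
By (2) and (3),
$$
dZ\,\tau=v+(\tilde P-P)\,dN\,\tau+(\partial_\zeta\tilde P)N=v+O(h^\kappa).
$$
Since $Z-Z_0=O(h^k)$, we obtain $g_0(Z)(dZ\,\tau,dZ\,\tau)=1+O(h^\kappa)$. This proves (4), once $Z$ is known to be a coordinate map.

If $k>2$, then $dZ\,\tau=v+(\partial_vP)N+O(h^{2k-1})$. Therefore
$$
g_0(Z)(dZ\,\tau,dZ\,\tau)=1+2g_0\big(v,(\partial_vP)N\big)+(\partial_{PN}g_0)(v,v)+O(h^{2k-2}).
$$
Differentiate $g_0P=d\psi_0^T$, and let $\Gamma$ denote the Christoffel symbols of $g_0$. The two middle terms sum to
$$
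\begin{aligned}
&2\langle\partial_v^2\psi_0,N\rangle-2(\partial_vg_0)(v,PN)+(\partial_{PN}g_0)(v,v)\\
&\qquad=2\langle\partial_v^2\psi_0-d\psi_0\,\Gamma(v,v),N\rangle=-b(v,v).
\end{aligned}
$$
Since $(g_0+\eta)(Z)(dZ\,\tau,dZ\,\tau)=1$, this gives (5).

*Step 3: inversion.* The map $\Theta=Z\circ\psi_1$ has $\Theta(0)=O(h)$. By Step 2, $d\Theta$ is uniformly invertible.

If $k>2$, then $\Theta$ is bounded in $C^{k-1}$. If $k<2$, consider the function $(d\tilde P(Z_0)\otimes N)\circ\psi_1$. By (2) and (3), it has size $O(h^{2k-2})$ and Lipschitz constant $O(h^{2k-3})$, so it is bounded in $C^{k-1}$. All other factors in $d\Theta$ are bounded in $C^{k-1}$ too.

In both cases $\Theta$ is bounded in some $C^{1+\gamma_0}$. By the inverse function theorem, it is uniformly bi-Lipschitz on a fixed ball $B_c$, and $\Phi=\Theta^{-1}$ is bounded in $C^{1+\gamma_0}$. Choose $c_1$ so that $\Sigma\cap B(y,c_1)\subset\psi_1(B_c)$. Then choose $c_2$ so that $B_{c_2}\subset Z(\Sigma\cap B(y,c_1))$. ∎

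## 3. An expansion of Ricci curvature under rough correspondences

In coordinates, Ricci curvature has the form $a(g)\partial^2g+a'(g)(\partial g,\partial g)$. Its linearization at $g_0$ is therefore
$$
\mathcal Rq=\sum_{|\nu|\le2}a_\nu\,\partial^\nu q,
$$
where $a_\nu$ is a smooth function of the derivatives of $g_0$ of order at most $2-|\nu|$.

Fix $K\in C_c^\infty(B_1)$ with integral $1$ and vanishing moments of orders $1,\dots,\lfloor s\rfloor$. Put $K_r=r^{-d}K(\cdot/r)$ and
$$
\Lambda_{r,z}=\sum_{|\nu|\le2}(-\partial)^\nu\big(K_r(\cdot-z)\,a_\nu\big).
$$
This continuous kernel acts on symmetric matrices, is supported in $B(z,r)$, and depends only on $g_0$. It satisfies
$$
\int\Lambda_{r,z}\,q=\int K_r(\cdot-z)\,\mathcal Rq,\qquad |\Lambda_{r,z}|\lesssim r^{-d-2},\qquad|\nabla_z\Lambda_{r,z}|\lesssim r^{-d-3}.\tag{7}
$$

**Lemma 5.** Fix $0<\gamma<1$. Let $\Phi$ be uniformly bi-Lipschitz and bounded in $C^{1+\gamma}$ on a ball of fixed radius about $z$. Let $g_0$ and $g_1$ be uniformly elliptic metrics, bounded in $C^s$, on balls of fixed radius about $z$ and $\Phi(z)$. Suppose that
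$$
\Phi^*g_1=g_0+\eta,\qquad\|\eta\|_{C^\gamma}\le\beta .
$$
Then, for small $\beta$ and $r$,
$$
(\Phi^*\mathrm{Ric}(g_1))(z)=\mathrm{Ric}(g_0)(z)+\int\Lambda_{r,z}\,\eta+O\big(r^{s-2}+\beta+\beta^2r^{-2}\big).
$$

*Proof.* Translate so that $z=\Phi(z)=0$, and write $\Lambda=\Lambda_{r,0}$.

*Step 1: $\Phi$ is close to a regular map.* Pass to harmonic coordinates for $g_1$ [8]. By Schauder estimates, they exist on a ball of fixed radius, and the coordinate change and its inverse are bounded in $C^{s+1}$. This preserves the hypotheses and the conclusion.

Put $E(g)=\sqrt{\det g}\,g^{-1}$. The Dirichlet form is invariant under $C^1$ isometries. So each component of $\Phi$ solves $\operatorname{div}(E(g_0+\eta)\nabla\Phi)=0$ weakly. On a fixed ball, solve
$$
\operatorname{div}(E(g_0)\nabla f)=\operatorname{div}\big((E(g_0)-E(g_0+\eta))\nabla\Phi\big)
$$
with zero boundary values.

For a uniformly elliptic divergence-form equation with $C^\gamma$ coefficients, the $C^{1+\gamma}$ norm of this solution is bounded by a constant times the $C^\gamma$ norm of the field on the right [10, Theorems 8.16, 8.33, 8.34]. Thus $\|f\|_{C^{1+\gamma}}\lesssim\beta$.

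The map $\Psi=\Phi-f+f(0)$ has $g_0$-harmonic components, so it is bounded in $C^{s+1}$ on a smaller ball. It fixes $0$ and is $O(\beta)$-close to $\Phi$ in $C^1$. Hence it is a diffeomorphism on a fixed ball. Define
$$
\tilde g=\Psi^*g_1,\qquad q=\tilde g-g_0,\qquad \mathrm{id}+w=\Psi^{-1}\circ\Phi .
$$
Then $g_0+\eta=(\mathrm{id}+w)^*\tilde g$, and
$$
w(0)=0,\qquad\|w\|_{C^1}\lesssim\beta,\qquad\|q\|_\infty\lesssim\beta,\qquad\|q\|_{C^s}\lesssim1 .
$$
In particular,
$$
(\Phi^*\mathrm{Ric}(g_1))(0)=\mathrm{Ric}(\tilde g)(0)+O(\beta).\tag{8}
$$

*Step 2: linearize between the two regular metrics.* Interpolation gives, for all small $\rho$,
$$
\|\nabla q\|_\infty\lesssim\beta/\rho+\rho^{s-1}.\tag{9}
$$
Taking $\rho=\sqrt\beta$ gives $|\nabla q|^2\lesssim\beta$. Hence
$$
|\mathrm{Ric}(\tilde g)-\mathrm{Ric}(g_0)-\mathcal Rq|\lesssim|q|\big(|q|+|\nabla q|+|\nabla^2q|\big)+|\nabla q|^2\lesssim\beta .
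$$
Both Ricci tensors are bounded in $C^{s-2}$. Integrating against $K_r$ gives
$$
\mathrm{Ric}(\tilde g)(0)-\mathrm{Ric}(g_0)(0)=\int\Lambda q+O(r^{s-2}+\beta).\tag{10}
$$

*Step 3: compare $q$ with $\eta$.* Write $\mathcal L_wT=w\cdot\nabla T+dw^TT+T\,dw$ for the Lie derivative. Taylor's formula gives $g_0+\eta=\tilde g+\mathcal L_w\tilde g+O(\beta^2)$.

On $B_r$ we have $|w|\lesssim\beta r$. So (9) with $\rho=r$ gives $|\mathcal L_wq|\lesssim\beta^2+r^s$ there. Therefore
$$
\eta=q+\mathcal L_wg_0+O(\beta^2+r^s)\quad\text{on }B_r.\tag{11}
$$

*Step 4: the Lie derivative is negligible.* For smooth $g_0$ and $w$, diffeomorphism invariance gives $\mathcal R(\mathcal L_wg_0)=\mathcal L_wR_0$, where $R_0=\mathrm{Ric}(g_0)$. Integrating by parts,
$$
\int\Lambda\,\mathcal L_wg_0=\int\Big(-\operatorname{div}(K_rw)\,R_0+K_r\,(dw^TR_0+R_0\,dw)\Big).
$$
Both sides are continuous in $(g_0,w)\in C^2\times C^1$, so the identity holds in our setting. Its right side is $O(\beta)$, because $|w|\lesssim\beta r$ and $|dw|\lesssim\beta$ on $B_r$.

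By (7) and (11), it follows that $\int\Lambda q=\int\Lambda\eta+O(\beta+\beta^2r^{-2}+r^{s-2})$. Combine this with (8) and (10). ∎

## 4. Proof of Theorem 1

### The pilot manifold

Fix a sequence that is dense in $\mathcal M$ for the Hausdorff distance. For each member, fix a maximal $h$-separated subset, called its net, and a chart at each net point. A net has $O(h^{-d})$ points.

Given $\mathbb X$ as in (a), let $\Sigma_0$ be the first member of the sequence with
$$
\max_{p\in\mathbb X}\operatorname{dist}(p,\Sigma_0)<2h^k .
$$
It exists because $\Sigma\in\mathcal M$, and it depends measurably on the data.

For $x\in\mathbb R^D$, let $y$ be the nearest net point of $\Sigma_0$, with ties broken in a fixed order. If $|x-y|\le4h$, use the objects of Section 2 at $y$. Put $z=Z(x)$ and $P=P(Z_0(x))$, and define
$$
\hat\Pi(x)=d\psi_0(Z_0(x))\,P,\qquad \hat R(x)=P^T\big(\mathrm{Ric}(g_0)(z)+\hat J(z)\big)P.
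$$
The correction $\hat J$ is specified below. Whenever the construction is undefined, output zero.

The points of $\Sigma$ nearest to the points of $\mathbb X$ are $2h$-dense in $\Sigma$ and lie within $3h^k$ of $\Sigma_0$. Every $x\in\Sigma$ has $|x-y|\le4h$, and so $z=O(h)$. Thus Lemma 4 applies. Step 2 of its proof gives
$$
\|\hat\Pi(x)-\Pi_x\|^2\lesssim h^{2k-2},
$$
which implies the assertions about tangent planes.

The tensor $\eta$ is bounded in $C^{\gamma_0}$ and is $O(h^\kappa)$. Given a small $\varepsilon'>0$, interpolation yields $\gamma>0$ with $\|\eta\|_{C^\gamma}\lesssim h^{\kappa-\varepsilon'}$. We take $\varepsilon'$ small enough that $2(\kappa-\varepsilon')\ge2k-2$.

Apply Lemma 5 with $g_1=d\psi_1^Td\psi_1$, and use (4). With $J(z)=\int\Lambda_{r,z}\eta$, we obtain
$$
\mathrm{Ric}_x(\tau,\tau)=\big(\mathrm{Ric}(g_0)(z)+J(z)\big)(P\tau,P\tau)+O\big(r^{s-2}+h^{\kappa-\varepsilon'}+r^{-2}h^{2k-2}\big).\tag{12}
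$$
This is uniform in $x\in\Sigma$ and unit $\tau\in T_x\Sigma$.

### Part (a)

Take $\hat J=0$. By (4) and (7), $|J|\lesssim r^{-2}h^\kappa$. Choose $r=h^{\kappa/s}$ and $\varepsilon'<2\kappa/s$. Then (12) gives $\ell\lesssim h^{\kappa(s-2)/s}$.

### Part (b)

Take $h=(\log^2n/n)^{1/d}$, and let $\mathbb X$ be the first half of the sample. A ball of small radius $\rho$ centred on $\Sigma$ has probability $\gtrsim\rho^d$. By a covering argument, $\mathbb X$ is $h$-dense except with probability $Ch^{-d}e^{-c\log^2n}$. Condition on such an $\mathbb X$.

If $k<2$, part (a) already gives the exponent $\alpha_3\ge\alpha$. So assume $k>2$, and put
$$
r=\max\big\{h^{(2k+d)/(2s+d)},\ h^{(2k-2)/s}\big\}\ge h .
$$

Choose $C_2$ so that $|Z(x)|\le(C_2-1)r$ whenever $|x-y|\le4h$, and let $B=B_{C_2r}$. Let $I$ be the set of indices in the second half of the sample with $|X_i-y|<c_1$ and $Z(X_i)\in B$. With $j_0=\sqrt{\det g_0}$, define
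$$
\hat J(z)=\frac{\int_Bj_0}{|I|}\sum_{i\in I}\frac{\Lambda_{r,z}(Z(X_i))\,b(X_i)}{j_0(Z(X_i))}.
$$

Fix a net point $y$ within $4h$ of $\Sigma$, and let $|z|\le(C_2-1)r$. By Chernoff's bound, $|I|\ge cnr^d$ except with probability $e^{-c\log^2n}$.

Given $I$, the points $Z(X_i)$, $i\in I$, are independent. Their density on $B$ is proportional to $\sqrt{\det(g_0+\eta)}=j_0(1+O(h^k))$. By (3) and (7), $\hat J(z)$ is therefore an average of $|I|$ independent terms of size $O(r^{-2}h^k)$. By (5), their mean is
$$
J(z)+O(r^{-2}h^{2k-2}).
$$

By Hoeffding's inequality, $\hat J(z)$ deviates from this mean by more than $r^{-2}h^k(h/r)^{d/2}$ with probability at most
$$
Ce^{-c|I|(h/r)^d}\le Ce^{-c'\log^2n}.
$$
Both $\hat J$ and its mean are $O(r^{-3}h^k)$-Lipschitz in $z$. Take a union bound over the net points and over a grid in $z$ of mesh $r(h/r)^{d/2}$. There are only polynomially many events. So, except with probability smaller than every power of $1/n$,
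$$
\sup_{y,z}|\hat J(z)-J(z)|\lesssim r^{-2}h^k(h/r)^{d/2}+r^{-2}h^{2k-2}\lesssim r^{s-2}.
$$
Since $r^{s-2}=h^{\min\{\alpha_2,\alpha_3\}}$, equation (12) gives $\ell\lesssim h^{\alpha-\varepsilon'}$. Taking $\varepsilon'<d\varepsilon$ finishes the proof. ∎

## 5. Proof of Theorem 2

Each class $\mathcal M$ is closed for the Hausdorff distance. To see this, let $\Sigma_i\to\Sigma$ and $x_i\to x$. By Arzelà–Ascoli, the charts at $x_i$ have a subsequence converging in $C^1$. The bounds and the covering property pass to the limit.

Enumerate all pairs $(\mathcal M_j,a_j)$, where $\mathcal M_j$ is a class of some dimension $d_j<D$ with rational parameters, and $a_j$ is a positive rational below its exponent $\alpha/d_j$. Let $(\hat\Pi_j,\hat R_j)$ be the estimator of Theorem 1(b) with error bound $n^{-a_j}$. Put $\rho_j=2n^{-a_j}$.

Call $j$ *accepted* if the sample is at Hausdorff distance less than $1/\log n$ from some member of $\mathcal M_j$. The distance from the sample to $\Sigma$ is almost surely $o(1/\log n)$. By closedness, each fixed $j$ is therefore eventually accepted if $\Sigma\in\mathcal M_j$, and eventually rejected otherwise.

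Consider pairs $(\Pi,Q)$ consisting of an orthogonal projection and a symmetric matrix. For accepted $j$, define the open set
$$
\mathcal C_j(x)=\big\{(\Pi,Q):\ \|\Pi-\hat\Pi_j(x)\|^2<\rho_j,\ \ \|\Pi(Q-\hat R_j(x))\Pi\|<\rho_j\big\}.
$$
For rejected $j$, let $\mathcal C_j(x)$ contain all pairs. Take the largest $m\le n$ for which $\mathcal C_1(x)\cap\dots\cap\mathcal C_m(x)$ is nonempty. Choose the first pair of a fixed dense sequence that lies in this intersection, and output $(\Pi,\Pi Q\Pi)$.

Fix $j$ with $\Sigma\in\mathcal M_j$, and extend $\mathrm{Ric}_x$ by zero on the normal space. By Borel–Cantelli, almost surely for all large $n$, the pair $(\Pi_x,\mathrm{Ric}_x)$ lies in $\mathcal C_1(x)\cap\dots\cap\mathcal C_j(x)$ for every $x\in\Sigma$. The chosen pair then lies in $\mathcal C_j(x)$. For unit $\tau\in T_x\Sigma$,
$$
|\hat\Pi_j(\tau-\Pi\tau)|\le\|\hat\Pi_j(I-\Pi)\|\,|(I-\Pi)\tau|\le2\rho_j .
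$$
The form $\hat R_j=\hat\Pi_j\hat R_j\hat\Pi_j$ is bounded, because it is bounded on $T_x\Sigma$ and $\hat\Pi_j$ is close to $\Pi_x$. Hence
$$
Q(\Pi\tau,\Pi\tau)=\hat R_j(\Pi\tau,\Pi\tau)+O(\rho_j)=\hat R_j(\tau,\tau)+O(\rho_j)=\mathrm{Ric}_x(\tau,\tau)+O(\rho_j).
$$
Since $\alpha$ is continuous in $(k,s)$, we can choose $a_j$ arbitrarily close to $\alpha/d$. For smooth $\Sigma$, take $s=k$ arbitrarily large, so that $\alpha=k-2$. ∎

## 6. Proof of Theorem 3

We use Le Cam's testing principle. Suppose two priors on $\mathcal M$ give sample laws at total variation distance $o(1)$. Suppose all manifolds involved share a point $x_0$ and a unit tangent vector $\tau_0$. If the target values at $(x_0,\tau_0)$ under the two priors are separated by $2\Delta$, then every estimator errs by at least $\Delta$, with probability at least $\frac12-o(1)$, on some manifold.

### 6.1 Embeddings with a prescribed metric

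We use circles of variable radius, as in Nash [14], and a finite iteration in the spirit of Källén [12].

Let $\mathbb T=\mathbb R^d/2\pi\mathbb Z^d$ and $\Xi=\{e_i\}\cup\{e_i+e_j:i<j\}$. The matrices $\xi\xi^T$, $\xi\in\Xi$, form a basis of the symmetric matrices. Put $A_0=\sum_\xi\xi\xi^T$. Every symmetric $A$ near $A_0$ can be written as $\sum_\xi a_\xi(A)^2\,\xi\xi^T$, with $a_\xi$ smooth and positive.

For a field $A(z)$ of such matrices, define the embedding
$$
u_A(z)=\big(a_\xi(A(z))\,e^{i\xi\cdot z}\big)_{\xi\in\Xi}\in\mathbb R^{d(d+1)} .
$$
It induces the metric $A+Q(A)$, where $Q(A)=\sum_\xi d(a_\xi\circ A)\otimes d(a_\xi\circ A)$.

Our fields will depend on a scale $\delta\to0$ and possibly on parameters. Write $f=O_\delta(a)$ if $f$, and each of its iterated derivatives with respect to $\delta\partial_z$ and the parameters, is $O(a)$. The constants may depend on the order of the derivative. Such an $f$ has $\|f\|_{C^t}=O(a\delta^{-t})$. Fix $M=s+k+2d+3$.

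**Lemma 6.** Fix $F\in C^\infty(\mathbb T)$. Let $\bar g$ be a smooth metric, which may depend on $\delta$ and the parameters, and let $\Phi=\mathrm{id}+O_\delta(\delta^{k+1})$. Suppose that
$$
G:=\Phi^*\bar g-dF^2=A_0+O_\delta(\delta^k).
$$
For small $\delta$ there is a field $A=G+O_\delta(\delta^{2k-2})$ such that $u=(u_A,F)$ induces the metric $\Phi^*\bar g+O_\delta(\delta^M)$. Moreover:

1. $A(z)$ is a function of a finite jet of $G$ at $z$, and $A=A_0$ on any open set where $G=A_0$.
2. If $G$ is even near $0$ and $G(0)=A_0$, then $A(0)=A_0$ and $dA(0)=0$. So $u(0)$ and $du(0)$ are the same for all such $G$.
3. If $\|\bar g\|_{C^s}$ and $\|\Phi-\mathrm{id}\|_{C^{k+1}}$ are at most $C_0$, then $u(\mathbb T)\in\mathcal M(k,s,L_0)$ for small $\delta$. Here $L_0$ depends only on $C_0,F,d,k,s$.

*Proof.* The expression $Q(A)$ is quadratic in $dA$, with coefficients smooth in $A$. Suppose $A$ and $A'$ are both $A_0+O_\delta(\delta^k)$, and $A-A'=O_\delta(a)$. Then
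$$
Q(A)=O_\delta(\delta^{2k-2}),\qquad Q(A)-Q(A')=O_\delta(\delta^{k-2}a).
$$
Set $A^{(0)}=G$ and $A^{(j+1)}=G-Q(A^{(j)})$. By induction,
$$
A^{(j)}+Q(A^{(j)})-G=A^{(j)}-A^{(j+1)}=O_\delta\big(\delta^{k+(j+1)(k-2)}\big).
$$
Since $k>2$, we can take $A=A^{(j)}$ for a fixed large $j$.

Item 1 is clear. For item 2, all iterates are even near $0$, so their differentials vanish at $0$, and so does each $Q(A^{(j)})$.

For item 3, use translates of $u\circ\Phi^{-1}$ as charts. They are bounded in $C^k$, because $G$ is and $\|A-G\|_{C^k}\to0$. The map $u\circ\Phi^{-1}$ is uniformly bi-Lipschitz on $\mathbb T$, because $z$ is read off from the arguments of the coordinates $\xi=e_i$. The metric it induces differs from $\bar g$ by $O(\delta^{M-s})$ in $C^s$. ∎

For parts (a) and (b), fix $0<\varepsilon<1$ and put
$$
\delta=2\pi\big/\lceil n^{(1+\varepsilon)/d}\rceil,\qquad\text{so that}\quad n\delta^d\asymp n^{-\varepsilon}.
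$$
Since $\varepsilon$ is arbitrary, it suffices to produce separations of order $\delta^\alpha$ and $\delta^{k-2}$, respectively.

### 6.2 The case $\alpha=\alpha_1$, and part (b)

Take $\bar g=A_0+dF^2$. Compare $\Phi=\mathrm{id}$ with a map $\Phi$ that equals the identity outside $B_\delta$. By Lemma 6(1), the two embeddings agree outside $B_\delta$. So the sample laws are at total variation distance $O(n\delta^d)\to0$. Let $y_1,\dots,y_d$ be $A_0$-orthonormal linear coordinates.

*Ricci curvature, $d\ge3$.* Let $F=\frac12(y_1^2+y_2^2)$ near $0$. The Gauss equation gives $\mathrm{Ric}(\bar g)(0)=dy_1^2+dy_2^2$.

Let $\Omega$ be the rotation by angle $\delta^k$ in the $(y_1,y_3)$-plane. Put $\Phi(z)=z+\chi_0(z/\delta)(\Omega z-z)$, where $\chi_0\in C_c^\infty(B_1)$ equals $1$ near $0$. Then $G$ is even near $0$ and $G(0)=A_0$, so Lemma 6 applies in full.

On the common unit tangent vector corresponding to $(\partial_{y_1}+\partial_{y_3})/\sqrt2$, the two Ricci curvatures differ by
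$$
\tfrac12\sin(2\delta^k)+O(\delta^{M-2})\asymp\delta^k .
$$

*Second fundamental form.* Take $F=0$ and $\Phi(z)=z+\delta^{k-2}\chi_0(z/\delta)\,y_1^3\,\partial_{y_1}$. Again Lemma 6 applies in full, and
$$
\partial_{y_1}^2A(0)=12\,\delta^{k-2}\,dy_1^2+O(\delta^{2k-4}).
$$
Thus $\partial_{y_1}^2u(0)$ changes by a vector of length $\asymp\delta^{k-2}$ with real entries in $\mathbb C^\Xi$. The common tangent space is purely imaginary, so this change is normal. This proves (b).

### 6.3 A curvature perturbation, and part (c)

Choose $\chi\in C_c^\infty(B_1)$ with $\int\chi=0$ and $\chi(y)=y^TA_0y$ near $0$. For $\theta\in[0,1]$ and small $r$, put
$$
g_\theta=\big(1+\theta r^s\chi(z/r)\big)^{2/d}A_0 .
$$
These metrics are bounded in $C^s$ and all have the same volume $V_0$. The conformal change formula gives
$$
\mathrm{Ric}(g_\theta)(0)=-\tfrac{4(d-1)}d\,\theta\,r^{s-2}A_0 .\tag{13}
$$

To prove (c), use instead $\delta=ch$ and $r=\delta^{k/s}$. Apply Lemma 6 with $F=0$, $\Phi=\mathrm{id}$ and $\bar g=g_\theta$, for $\theta=0,1$. For small $c$, the two manifolds are within Hausdorff distance $h^k$. A finite $h/2$-dense subset of one is then admissible data for both. By (13), their Ricci curvatures on a common tangent vector differ by $\asymp h^{k(s-2)/s}$.

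### 6.4 The case $\alpha=\alpha_2$

We hide the perturbation $g_\theta$ behind a random reparametrization at scale $\delta$. Return to $\delta\asymp n^{-(1+\varepsilon)/d}$ and put
$$
r=\delta^{(2k+d)/(2s+d)}\ge\delta,\qquad \lambda=r^s\delta^{-k}=(\delta/r)^{d/2}.
$$
Then $r^{s-2}=\delta^{\alpha_2}$. Using $\alpha_2\le\alpha_3$ for the first inequality, we have
$$
\delta^{k-2}\le\lambda\le1,\qquad \lambda^2nr^d=n\delta^d\asymp n^{-\varepsilon}.\tag{14}
$$

**The priors.** Fix an integer $m>1/\varepsilon$. Choose $\zeta\in C_c^\infty((-1,1)^d)$ with $\sum_{p\in\mathbb Z^d}\zeta(\cdot-p)=1$. For each nonzero $p\in\mathbb Z^d$ modulo $2\pi/\delta$, let $\omega_p$ be an $\mathbb R^d$-valued polynomial of degree at most $m$, with coefficients in $[-1,1]$. Put
$$
Y_\omega(y)=c_m\sum_{p\ne0}\zeta(y-p)\,\omega_p(y-p),\qquad \Phi_\omega(z)=z+\delta^{k+1}Y_\omega(z/\delta).
$$
Here $c_m>0$ is chosen so that $\|Y_\omega\|_{C^{\lceil k\rceil+1}}\le1$.

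Apply Lemma 6 with $F=0$ and $G=\Phi_\omega^*g_\theta$. This gives fields $A=A_{\theta,\omega}$ and manifolds in $\mathcal M(k,s,L_0)$, with $L_0$ independent of $m$. Near $0$ we have $G=g_\theta$. So all these manifolds share $u(0)$ and $du(0)$. By (13), the cases $\theta=0$ and $\theta=1$ have Ricci curvatures separated by $\asymp\delta^{\alpha_2}$.

Draw the coefficients of $\omega$ independently with density $\cos^2(\pi t/2)$ on $[-1,1]$. Their joint density $\mu$ vanishes on the boundary of the cube, and each coordinate has finite Fisher information. It remains to show that the resulting sample laws for $\theta=0$ and $\theta=1$ are at total variation distance $o(1)$. Constants may now depend on $m$.

**The observations.** The sample is a function of the pairs $(z_i,A(z_i))$. Given $\omega$, the $z_i$ are independent with density proportional to the induced volume. At a cost $O(n\delta^M)\to0$ in total variation, we replace this density by
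$$
f_{\theta,\omega}=\sqrt{\det G}\,/V_0 .
$$
It integrates to $1$, and $\log f_{\theta,\omega}=\text{const}+O_\delta(\delta^k)$.

Put $\mathsf SY=A_0\,dY+dY^TA_0$. Expanding $G$ and using Lemma 6 and (14),
$$
\begin{aligned}
\delta^{-k}(A(z)-A_0)&=(\mathsf SY_\omega)(z/\delta)+O_\delta(r^s\delta^{-k}+\delta^{k-2})\\
&=(\mathsf SY_\omega)(z/\delta)+O_\delta(\lambda).
\end{aligned}\tag{15}
$$
The values $A(z)$ and $f_{\theta,\omega}(z)$ depend on $\omega_p$ only if $|z-\delta p|_\infty<\delta$. They depend on $\theta$ only if $|z|\le2r$.

**Clusters.** Join $z_i$ and $z_j$ if $|z_i-z_j|_\infty<2\delta$, and call the connected components *clusters*. The *block* $\omega_c$ of a cluster $c$ consists of those $\omega_p$ with $|z_i-\delta p|_\infty<\delta$ for some $i\in c$. Different clusters have disjoint blocks. A cluster and its points are *active* if the cluster meets $\bar B_{2r}$. Put
$$
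W_i=\prod_{j\ne i}\max\{1,\ \delta/|z_i-z_j|\},\qquad W_c=\max_{i\in c}W_i .
$$
Let $\mathcal G$ be the set of configurations $\mathbf z=(z_1,\dots,z_n)$ such that:

1. every cluster has at most $m$ points;
2. no point has $|z_i|_\infty<\delta$;
3. all mutual distances are at least $n^{-2}$;
4. $\lambda^2\sum_{i\text{ active}}W_i^2\le n^{-\varepsilon/2}$.

The densities are uniformly bounded. So conditions 1, 2 and 3 fail with probabilities $O(n(n\delta^d)^m)$, $O(n\delta^d)$ and $O(n^{2-2d})$, all of which tend to zero.

Under condition 1, active points lie in $B_{Cr}$. Given $\omega$ and $z_i$, the expectation of $W_i^2$ times the indicator of condition 3 is at most
$$
\Big(1+C\int_{n^{-2}\le|y|\le\delta}\frac{\delta^2}{|y|^2}\,dy\Big)^n\le(1+C\delta^d\log n)^n\le2 .
$$
Here we used $d\ge2$. Markov's inequality and (14) now handle condition 4. Thus $\mathbb P(\mathcal G)\to1$, uniformly in $\theta$ and $\omega$.

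**Interpolation on a cluster.** Fix $\mathbf z\in\mathcal G$ and an active cluster $c$. Put $y_i=z_i/\delta$ and define the linear map
$$
\mathsf L_c\,\omega_c=\big(\mathsf SY_\omega(y_i)\big)_{i\in c}.
$$
We claim that it has a linear right inverse $\mathsf R_c$ with $\|\mathsf R_c\|\lesssim W_c$.

Choose a rotation $\Omega$ such that $|\langle \Omega\xi,y_i-y_j\rangle|\gtrsim|y_i-y_j|$ for all $\xi\in\Xi$ and $i,j\in c$. A random rotation works with positive probability, because there are boundedly many conditions. The choice can be made measurably from a countable dense set.

Fix $i_0\in c$ and put $t_\xi(y)=\langle \Omega\xi,y-y_{i_0}\rangle$. Given symmetric matrices $T_i$, write
$$
T_i=\sum_\xi b_{i\xi}\,(\Omega\xi)(\Omega\xi)^T .
$$
Let $q_\xi'$ be the Lagrange polynomial with $q_\xi'(t_\xi(y_i))=b_{i\xi}$, and let $q_\xi$ be its primitive vanishing at $0$. The coefficients of $q_\xi$ are $O(W_c\max_i|T_i|)$. The field
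$$
Y=\tfrac12A_0^{-1}\sum_\xi q_\xi(t_\xi)\,\Omega\xi
$$
has degree at most $m$ and satisfies $\mathsf SY(y_i)=T_i$.

Set $\omega_p(\cdot-p)=Y/c_m$ throughout the block. By condition 2 and the partition of unity, $Y_\omega=Y$ near each $y_i$. This proves the claim.

**Compensating a change of $\theta$.** By (15), the normalized observations on $c$ are $\mathsf L_c\omega_c+H_c(\theta,\omega_c)$. The first and second derivatives of $H_c$ are $O(\lambda)$. By condition 4, $\lambda W_c\le n^{-\varepsilon/4}$. For large $n$ we may therefore define
$$
V_c=-\mathsf R_c\big(I+\partial_\omega H_c\,\mathsf R_c\big)^{-1}\partial_\theta H_c .
$$
This vector field on the block satisfies
$$
(\mathsf L_c+\partial_\omega H_c)V_c=-\partial_\theta H_c,\qquad |V_c|+|\nabla_\omega V_c|\lesssim\lambda W_c .\tag{16}
$$
Let $V$ equal $V_c$ on each active block and $0$ on all other coordinates. Then the observation vector $\mathcal A=(A(z_i))_{i\le n}$ satisfies
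$$
(\partial_\theta+V\cdot\nabla_\omega)\,\mathcal A=0 .
$$

**The total variation bound.** Let $\rho=\mu(\omega)\prod_if_{\theta,\omega}(z_i)$ be the joint density of $(\omega,\mathbf z)$. For fixed $\mathbf z\in\mathcal G$ and a smooth test function $\phi$, integration by parts gives
$$
\frac d{d\theta}\int \phi(\mathcal A)\,\rho\,d\omega=\int \phi(\mathcal A)\,S\,\rho\,d\omega,\qquad S=\frac{\partial_\theta\rho+\operatorname{div}_\omega(\rho V)}{\rho}.
$$
There is no boundary term, because $\mu$ vanishes on the boundary. Integrate in $\theta$, take the supremum over $|\phi|\le1$, and integrate in $\mathbf z$. The total variation distance is then at most
$$
o(1)+\int_0^1\mathbb E_\theta\big[|S|\,\mathbf 1_{\mathcal G}\big]\,d\theta .\tag{17}
$$

We have $S=\sum_{c\text{ active}}S_c$, where
$$
S_c=\operatorname{div}V_c+V_c\cdot\nabla\log\mu+\sum_{i\in c}(\partial_\theta+V_c\cdot\nabla_\omega)\log f_{\theta,\omega}(z_i).
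$$
Given $\mathbf z$, the blocks are independent, and $S_c$ depends only on its own block. The conditional density of a block is at most twice its prior density, because a cluster has at most $m$ points. By (16), the finite Fisher information, and $\delta^k\le\lambda$,
$$
\operatorname{Var}_\theta(S\mid\mathbf z)\le\sum_{c\text{ active}}\mathbb E_\theta[S_c^2\mid\mathbf z]\lesssim\lambda^2\sum_{c\text{ active}}W_c^2\le n^{-\varepsilon/2}.
$$

The term $\operatorname{div}_\omega(\rho V)$ integrates to zero. Hence $\mathbb E_\theta[S\mid\mathbf z]=\mathbb E_\theta[S^0\mid\mathbf z]$, where
$$
S^0=\sum_{i=1}^n\partial_\theta\log f_{\theta,\omega}(z_i).
$$
Given $\omega$, these summands are independent and centred. They are $O(\lambda)$ and vanish outside $\bar B_{2r}$. So (14) gives $\mathbb E_\theta(S^0)^2\lesssim nr^d\lambda^2\lesssim n^{-\varepsilon}$.

It follows that $\mathbb E_\theta[S^2\mathbf 1_{\mathcal G}]\lesssim n^{-\varepsilon/2}$, uniformly in $\theta$. Thus (17) tends to zero, which completes the proof of Theorem 3. ∎
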